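\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title[The wave equation in convex domains]{Sharp $L^p$-bounds for the wave equation in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet wave group on a compact $d$-dimensional Riemannian manifold with strictly convex boundary satisfies the Euclidean fixed time $L^p$ estimates, with the endpoint loss of $(d-1)|1/p-1/2|$ derivatives. This fails for general smooth boundaries: there is a smooth convex planar domain in which the loss is $d|1/p-1/2|$, the largest possible.
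\end{abstract}

\maketitle

\section*{Introduction}

Let $\Om$ be a compact Riemannian manifold of dimension $d\ge2$ and let $L$ be its positive Laplacian, with the Dirichlet condition if there is a boundary. For the solution of
\[
(\partial_t^2+L)u=0,\qquad u|_{t=0}=f,\qquad \partial_tu|_{t=0}=g,
\]
we ask for the least $\gamma$ such that, at a given time $t$,
\begin{equation}\label{sob}
\|u(t)\|_p\lc\|(I+L)^{\gamma/2}f\|_p+\|(I+L)^{(\gamma-1)/2}g\|_p .
\end{equation}
Conservation of energy and Sobolev embedding give \eqref{sob} for $\gamma>d|1/p-1/2|$. If there is no boundary, the sharp exponent for $1<p<\infty$ is $(d-1)|1/p-1/2|$. This theorem of Seeger, Sogge and Stein \cite{SSS} extends the Euclidean results of Miyachi \cite{Mi} and Peral \cite{Pe}. Its proof depends on the wave group being a Fourier integral operator.

Much less is known when this structure is lost. Smith and Sogge \cite{SS1} obtained the Euclidean exponent outside a strictly convex obstacle, where a ray meets the boundary at most once. M\"uller and Seeger \cite{MS} obtained it for the sub-Laplacian on groups of Heisenberg type, although there the wave front of a point has infinitely many cusps at every positive time. Martini and M\"uller \cite{MM} treated M\'etivier groups, up to the endpoint.

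An unbounded number of cusps also occurs for the ordinary wave equation \emph{inside} a convex domain, because a ray that meets the boundary at a small angle $\theta$ is reflected about $1/\theta$ times in unit time. Other Euclidean estimates are known to fail in this situation, among them the bounds for spectral clusters (see \cite{SS2}) and the dispersive estimate (Ivanovici, Lebeau and Planchon \cite{ILP}, and \cite{ILLP}). To our knowledge the sharp form of \eqref{sob} has not been determined, even for the disc. We prove the following.

\medskip
\noindent{\bf Theorem.} {\it Let $1<p<\infty$. If the boundary of $\Om$ is strictly convex, then \eqref{sob} holds at every time with $\gamma=(d-1)|1/p-1/2|$. There is, however, a bounded convex domain in $\R^2$ with $C^\infty$ boundary in which \eqref{sob} fails at $t=1$ for every $\gamma<2|1/p-1/2|$.}
\medskip

The plan for the first part comes from \cite{MS}. There the wave operator is split according to the number of turns of a geodesic, the pieces have summable $L^1$ bounds, and this gain pays for a loss in their Hardy space bounds. Here the number of reflections takes that role. We use the parametrix of Melrose and Taylor \cite{MT} and expand it in reflections, as in \cite{ILP,ILLP}. The new ingredient is a class of wave packets, thinner in frequency than the plates of \cite{SSS,Sm}, which is preserved both by $1/\theta$ reflections and by a change of the microlocal normal form. With these packets no analysis of the caustics is needed, and the local parametrix can be continued to arbitrary times.

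The domain in the second part contains chains of very flat circular arcs. They defocus nearly tangent rays by the mechanism of Bunimovich \cite{Bu}. That zeros of the curvature destroy the regular behavior of such rays goes back to Mather \cite{Ma}.

\section{The main results}

We call $\partial\Om$ \emph{strictly convex} if it is $C^\infty$ and its second fundamental form is positive definite, with the sign it has for a Euclidean ball. We take $\Om$ connected with $\partial\Om\neq\emptyset$, and put $P=\sqrt L$. The class $S^{-\gamma}$ consists of the smooth functions with $|a^{(j)}(s)|\le C_j(1+|s|)^{-\gamma-j}$ for all $j$.

\begin{theorem}\label{main}
Let $\partial\Om$ be strictly convex, $1<p<\infty$, $\gamma=(d-1)|1/p-1/2|$ and $a\in S^{-\gamma}$. Then $a(P)e^{itP}$ is bounded on $L^p(\Om)$ for every $t\ne0$.
\end{theorem}

\begin{theorem}\label{mainL1}
Let $\partial\Om$ be strictly convex, $\chi\in C_c^\infty(0,\infty)$ and $t\neq0$. Then
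\[
\|\chi(P/\la)e^{itP}\|_{L^1\to L^1}\lc\la^{(d-1)/2},\qquad\la\ge1 .
\]
\end{theorem}

\begin{theorem}\label{counter}
There is a bounded convex domain $\Om\subset\R^2$ with $C^\infty$ boundary such that $P^{-\gamma}e^{iP}$ is unbounded on $L^p(\Om)$ whenever $1<p<\infty$ and $\gamma<2|1/p-1/2|$.
\end{theorem}

\begin{remarks*}
(i) The bounds in Theorems \ref{main} and \ref{mainL1} are uniform for $t$ in compact subsets of $\R\setminus\{0\}$. We do not study the limit $t\to0$.

(ii) For small $t\ne0$ there are waves which do not reach the boundary. So the exponents in these two theorems cannot be lowered, by \cite{SSS}.
\end{remarks*}

\section{Notation}

We fix $0<t_0<T$ and consider times in $[t_0,T]$. Negative times follow by complex conjugation. The frequency $\la$ is large and $h=\la^{-1/2}$. The Gaussian upper bound for the heat kernel implies
\begin{equation}\label{bern}
\|\chi(P/\la)\|_{L^p\to L^p}\lc1\quad(1\le p\le\infty),\qquad\|\chi(P/\la)\|_{L^1\to L^2}\lc\la^{d/2},
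\end{equation}
uniformly for $\chi$ in bounded subsets of $C_c^\infty(0,\infty)$; see \cite{DOS}.

A function is \emph{negligible} if it and all its derivatives are $O(\la^{-N})$ for every $N$. On $\R^d$ we require this for all Schwartz seminorms. For a function that depends linearly on $f$ the bound is $O(\la^{-N}\|f\|_1)$. The sign $\equiv$ denotes equality up to negligible terms.

A \emph{superposition of mass $m$} of functions $\varphi_z$ is an integral $\int\varphi_z\,d\nu(z)$, where $\nu$ has total variation $O(m)$. A \emph{canonical operator} is a Fourier integral operator with a symbol of type $(1,0)$ and a compactly supported kernel, associated with a local canonical graph.

For $\xi=(\xi_1,\xi'',\xi_d)\in\R\times\R^{d-2}\times(0,\infty)$ we write
\[
\alpha=\xi_1/\xi_d,\qquad\eta=\xi''/\xi_d,\qquad\om=\xi_1\xi_d^{-1/3}.
\]

\section{Background on the boundary problem}

\subsection{\it Free waves and their traces}\label{free}
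Attach $\partial\Om\times[0,\infty)$ to $\Om$, with a metric for which all the parallel hypersurfaces are strictly convex. In the resulting complete manifold $\widetilde\Om$ a geodesic that leaves $\Om$ never returns. Let $\rho$ be the signed distance to $\partial\Om$, positive in $\Om$. Put $Y=\R\times\partial\Om$ and $\Box=\partial_t^2-\Delta$.

Let $f$ be smooth and supported in the interior of $\Om$. Denote by $Ef$ the solution of $\Box u=\delta(t)\otimes f$ on $\R\times\widetilde\Om$ that vanishes for $t<0$, and put $Kf=Ef|_Y$. For $g$ on $Y$ vanishing in the far past, let $\cD g$ be the solution of $\Box u=0$ in $\R\times\Om$, $u|_Y=g$, that vanishes in the far past. Then
\begin{equation}\label{dirichlet}
P^{-1}\sin(tP)f=Ef(t)-\cD Kf(t)\quad\text{in }\Om,\qquad t>0 .
\end{equation}
By the energy estimates, a function $u$ that vanishes in the far past is negligible up to a given time if $\Box u$ and $u|_Y$ are.

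We also use the backward solution $v$ of $\Box v=g\,\delta_Y+F$ on $\R\times\widetilde\Om$, for compactly supported $g$ and $F$. The supremum of $|v(0,\cdot)|$ is controlled by the suprema of finitely many $t$-derivatives of $g$ and $F$. This follows from the energy estimates for $\partial_t^kv$ and elliptic regularity in $x$. By duality, $K$ maps $L^1(\Om)$ boundedly into some space $H^{-k}_{\rm loc}(Y)$.

\subsection{\it Airy functions}
Put $A_\pm=\frac12(\Ai\mp i\Bi)$, so that $\Ai=A_++A_-$. For $\om\ge c>0$,
\begin{equation}\label{airy}
A_\pm(-\om)=m(\om)e^{\pm i\vartheta(\om)},\qquad\vartheta(\om)=\tfrac23\om^{3/2}-\tfrac\pi4+\vartheta_1(\om).
\end{equation}
Here $m\approx\om^{-1/4}$ and $\vartheta_1$ are symbols of orders $-1/4$ and $-3/2$, and $\vartheta'\approx\om^{1/2}$. On $[-2,\infty)$ the function $\Ai$ is positive, and $-\log\Ai(w)$ is a symbol with leading term $\frac23w^{3/2}$. Hence
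\begin{equation}\label{quot}
\Big|\partial_w^j(s\partial_s)^k\,\frac{\Ai(w+s)}{\Ai(w)}\Big|\lc e^{-cs},\qquad w\ge-2,\ s\ge0 .
\end{equation}
With $\Ai'$ in the numerator there is an additional factor $(1+|w|)^{1/2}$.

\subsection{\it The Melrose--Taylor parametrix}
A covector $(t,x,\tau,\nu)\in T^*Y$ is hyperbolic, glancing or elliptic according as $|\tau|>|\nu|$, $|\tau|=|\nu|$ or $|\tau|<|\nu|$. The following result rests on Melrose's equivalence of glancing hypersurfaces \cite{Me}. It is proved in \cite[Ch.~4]{MT}; see also \cite{Es,Zw,ILLP}, and \cite{Ga} for its use on both sides of a convex hypersurface.

\begin{prop}\label{MT}
Let a glancing covector over $(\bar t,\bar x)$ be given. There are a neighborhood $\cU$ of $(\bar t,\bar x)$ in $\R\times\widetilde\Om$ and a conic neighborhood $\Gamma$ of $e_d$ in $\R^d$, and on $\cU\times\Gamma$ there are smooth real functions $\psi,\zeta$, homogeneous of degrees $1$ and $2/3$, an elliptic symbol $p_0\in S^0$ and a symbol $p_1\in S^{-1/3}$, with the following properties.

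\textup{(i)} $\zeta=\xi_d^{2/3}(\alpha-\rho e)$, where $e>0$ is homogeneous of degree $0$, and $p_1=0$ on $Y$.

\textup{(ii)} $\psi_0=\psi|_Y$ has a nonsingular mixed Hessian. The canonical transformation $(\nabla_\xi\psi_0,\xi)\mapsto(t,x,d_{t,x}\psi_0)$ maps $(0,e_d)$ to the direction of the given covector, $\{\xi_1=0\}$ to the glancing set and $\{\xi_1>0\}$ to the hyperbolic set.

\textup{(iii)} For every solution $A$ of Airy's equation the function
\[
G_A=e^{i\psi}\big(p_0A(-\zeta)+p_1A'(-\zeta)\big)
\]
satisfies $\Box G_A=e^{i\psi}(r_0A(-\zeta)+r_1A'(-\zeta))$. Modulo $S^{-\infty}$, the symbols $r_0,r_1\in S^2$ vanish where $\zeta\ge0$ and vanish to infinite order on $Y$.
\end{prop}

We call these data a \emph{chart}, and shrink $\cU$ and $\Gamma$ when convenient. Put $G=G_{\Ai}$ and, for $\widehat F$ supported in $\Gamma$,
\[
\cG F=\int G\,\widehat F\,d\xi,\qquad JF=\int e^{i\psi_0}p_0\,\widehat F\,d\xi .
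\]
Both are tacitly multiplied by a cutoff in $C_c^\infty(\cU)$ which equals $1$ near $(\bar t,\bar x)$. Then $J$ is a canonical operator, elliptic near $(0,e_d)$, and
\begin{equation}\label{trace}
\cG F|_Y=J\big(\Ai(-\om(D))F\big).
\end{equation}
By (iii) and the decay of $\Ai$, the function $\Box G$ is negligible for $|\xi|\approx\la$.

The integral formula for $\Ai$ gives, modulo $S^{-\infty}$,
\begin{equation}\label{Phi}
G=\xi_d^{1/3}\int e^{i\Phi}p\,d\sigma,\qquad\Phi=\psi+\xi_d\big(\tfrac13\sigma^3-\sigma(\alpha-\rho e)\big),
\end{equation}
with $p\in S^0$ supported in a small interval $|\sigma|\le\sigma_0$. Put
\[
g=\xi_d^{-1}\partial_\sigma\Phi=\sigma^2-\alpha+\rho e .
\]
The lines in $\{\xi_1=0\}$ on which only $y_1$ varies correspond to the gliding rays, and $t$ is a parameter along those. This has two consequences for fixed $t$ and $\xi$.

(a) The image of $\partial\Om$ under $x\mapsto\nabla_\xi\psi_0$ is transversal to $e_1$. So it lies in a Lipschitz graph $\{u_1=s(u')\}$, where $u'=(u_2,\dots,u_d)$.

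(b) The map $(x,\sigma)\mapsto(\nabla_\xi\Phi,g)$ is a diffeomorphism onto its image. Indeed, at the base point $\partial_\sigma\nabla_\xi\Phi=-e_1$ and $dg=e\,d\rho$.

By (b), $F\mapsto\cG F(t,\cdot)$ is a canonical operator of order $-1/6$.

\subsection{\it Plates}
A \emph{plate} is a function on $\R^d$ whose Fourier transform, after a rotation, is $e^{-iy\cdot\xi}a(h\xi_1,\dots,h\xi_{d-1},\xi_d/\la)$. Here $a$ lies in a bounded set of Schwartz functions supported where the last variable is $\approx1$. Plates have $L^1$ norm $O(1)$. A canonical operator of order $0$ maps a plate to a bounded sum of plates, up to a negligible term (Smith \cite{Sm}; the proof of Lemma \ref{change} below, with $\theta=\eps=1$, also shows this).

\begin{lemma}\label{plates}
Let $\beta\in C_c^\infty(\R^d\setminus\{0\})$. Then $\beta(D/\la)f$ is a superposition of plates of mass $\la^{(d-1)/2}\|f\|_1$. If $f$ is supported in a ball of radius $r\in[\la^{-1},\la^{-1/2}]$, it is also a superposition of mass $r^{1/2}\|f\|_2$.
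\end{lemma}

\begin{proof}
Write $\beta(D/\la)f=\sum f_\nu$, using $O(h^{1-d})$ sectors of aperture $h$ with axes $e_\nu$. Each $f_\nu$ equals its convolution with a plate. So the mass is $\sum\|f_\nu\|_1$, and the first claim follows.

For the second let the ball be centered at $0$, and put $w_\nu=(1+|e_\nu\cdot x|/r+|x|/h)^d$. By Plancherel's theorem and the Leibniz rule, $\sum\|w_\nu f_\nu\|_2^2\lc\|f\|_2^2$. Since $\sum\|w_\nu^{-1}\|_2^2\lc r$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Wave packets near the glancing set}

Let $\la^{-1/3}\lc\theta\le1$ and
\[
\eps=\min\{1,\theta^2/h\},\qquad\delta=\theta^{1/2}h .
\]
Then
\begin{equation}\label{scales}
h/\theta\lc\min\{\eps,\la^{-1/6}\},\qquad\delta\lc\theta^2,\qquad\theta/\eps\lc\theta^{1/2}.
\end{equation}
Given $\xi^0=(\theta^2,\eta^0,1)$ with $|\eta^0|\lc1$, and $b\approx1$, introduce coordinates $v$ by
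\[
\xi(v)=\la\big((b+\eps v_d)\,\xi^0+h\,(\theta v_1,v'',0)\big).
\]
An \emph{amplitude} is a member of a bounded set of Schwartz functions of $v$, supported where $b+\eps v_d\approx1$ and $|(v_1,v'')|\le\la^{1/20}$. On this set $\alpha\approx\theta^2$ and $\om\approx\la^{2/3}\theta^2$. A \emph{packet of angle $\theta$ with center $(y^0,\xi^0)$} is a function $\varphi$ with
\[
\widehat\varphi(\xi(v))=e^{-iy^0\cdot\xi(v)}a(v),\qquad a\text{ an amplitude}.
\]
The constants in this definition will change only a bounded number of times.

\subsection{\it Reflections}
\begin{lemma}\label{mult}
Let $\Psi$ be smooth, real and homogeneous of degree $1$, or let $\Psi=N\vartheta(\om)$ with $|N|\lc1/\theta$. Then $e^{i\Psi(D)}$ maps a packet with center $(y^0,\xi^0)$ to a packet with center $(y^0-\nabla\Psi(\xi(0)),\xi^0)$.
\end{lemma}

\begin{proof}
It suffices to show that the $v$-derivatives of $\Psi$ of order at least two are bounded by polynomials in $|v|$. We have
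\[
(\alpha,\eta)=(\theta^2,\eta^0)+h(\theta v_1,v'')/(b+\eps v_d).
\]
In the first case write $\Psi=\xi_d\Psi(\alpha,\eta,1)$ and expand about $(\theta^2,\eta^0)$. The terms of order at most one are linear in $\xi$, and the remainder carries the factor $\la h^2=1$. The same argument applies to $N\om^{3/2}=N\xi_d\alpha^{3/2}$, where the factor is $|N|\la\theta^3(h/\theta)^2\lc1$.

Finally, $\vartheta_1(\om)=O(\la^{-1}\theta^{-3})$, and each $v$-derivative gains $\eps$ by \eqref{scales}. The factor for $N\vartheta_1$ is therefore $O(\eps^2\la^{-1}\theta^{-4})=O(1)$.
\end{proof}

\subsection{\it Change of chart}
\begin{lemma}\label{change}
Let $W$ be a canonical operator of order $0$ whose canonical transformation $(y,\xi)\mapsto(\tilde y,\tilde\xi)$ satisfies $\xi_d\approx|\xi|$ and $\tilde\xi_d\approx|\tilde\xi|$, and preserves $\{\xi_1=0\}$ and $\{\xi_1>0\}$. Up to a negligible term, $W$ maps a packet of angle $\theta$ to a packet of angle $\tilde\theta\approx\theta$. The center is moved by the canonical transformation.
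\end{lemma}

\begin{proof}
The quotient $\tilde\alpha/\alpha$ is smooth and positive, so $\tilde\theta\approx\theta$. Consider the affine functions $v_j(\xi)$ and
\[
q_1=\frac{\theta(y_1-y_1^0)}h,\qquad q''=\frac{(y-y^0)''}h,\qquad q_d=\frac{\eps\,\xi^0\cdot(y-y^0)}{h^2}.
\]
The corresponding operators act on amplitudes as $v_j$ and $i\partial_{v_j}$. Hence a function with frequencies in $\{\xi_d\approx\la\}$ is a packet, up to a negligible term, if all products of these operators map it to functions of $L^2$ norm $O(|\det\partial\xi/\partial v|^{1/2})$. The converse also holds.

Let $\fM$ be the algebra of polynomials in $v,q$ whose coefficients are functions of $(y,\xi/\la)$, bounded in $C^\infty$. In the variables $(y,\xi/\la)$ the gradients of $v_j$ and $q_j$ are $O(\la)$. So their commutators with semiclassical pseudodifferential operators of order $0$, with parameter $1/\la$, are again of order $0$. For the same reason the remainders in Egorov's theorem, applied to the new functions $\tilde v_j,\tilde q_j$, are of order $0$. We may factor $W$ into an elliptic operator and a pseudodifferential one. It is then enough to prove that $\tilde v_j,\tilde q_j\in\fM$ as functions of $(y,\xi)$.

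Write $[f]$ for $f$ minus its value at $(y^0,\xi(0))$. Then
\[
[y_1]\in\tfrac h\theta\fM,\qquad[\alpha]\in\theta h\fM,\qquad[\eta],[y_2],\dots,[y_d]\in h\fM .
\]
Thus $[f]\in\frac h\theta\fM$ for every smooth $f(y,\alpha,\eta)$, which settles $\tilde q_1$. Call $f$ \emph{slow} if
\[
f=f_0(y_2,\dots,y_d,\eta)+\alpha f_1(y,\alpha,\eta)+\theta^2f_2(y,\alpha,\eta)
\]
with $f_0,f_1,f_2$ bounded in $C^\infty$. By Taylor's formula a slow $f$ has $[f]\in h\fM$, and $[f]\in\theta h\fM$ if $f_0=0$. Moreover its first order Taylor remainder lies in $h^2\fM$.

The functions $\tilde y_2,\dots,\tilde y_d$, $\tilde\eta$ and $\tilde\xi_d$ Poisson commute with $\tilde\xi_1$. On $\{\xi_1=0\}$ they are therefore independent of $y_1$. So $\tilde y_2,\dots,\tilde y_d$, $\tilde\eta$ and $\tilde\xi_d/\xi_d$ are slow, and $\tilde\alpha$ is slow with $f_0=0$. This settles $\tilde v$ and $\tilde q''$.

The function $\tilde\xi^0\cdot\tilde y$ is slow as well. Since $\tilde\xi\cdot d\tilde y=\xi\cdot dy$, its differential at the center is a bounded multiple of $\xi^0\cdot dy$. Hence $[\tilde\xi^0\cdot\tilde y]\in\eps^{-1}h^2\fM$, which means $\tilde q_d\in\fM$.
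\end{proof}

\subsection{\it The Airy factor}
Let $g^0$ and $\nabla_\xi\Phi^0$ denote the values of $g$ and $\nabla_\xi\Phi$ at $\xi^0$. For $\rho\ge0$ we have, by \eqref{scales},
\begin{equation}\label{layer}
1+(\sigma^2+\rho)/\theta^2\lc1+|g^0|/\delta .
\end{equation}

\begin{lemma}\label{airylemma}
Let $a$ be an amplitude, $(t,x)\in\cU$, $x\in\Om$ and $k\ge1$. Then, with $\xi=\xi(v)$,
\[
G(t,x,\xi)a(v)\equiv\la^{1/3}\int_{|\sigma|\le\sigma_0}e^{i\xi\cdot\nabla_\xi\Phi^0}a_{t,x,\sigma}(v)\,\frac{d\sigma}{(1+|g^0|/\delta)^k},
\]
where the $a_{t,x,\sigma}$ are amplitudes, uniformly in $t,x,\sigma$.
\end{lemma}

\begin{proof}
Put $w=g/\delta$. Integrate by parts $k$ times in \eqref{Phi}, using
\[
e^{i\Phi}=(1+w^2)^{-1}\Big(1+\frac{w}{i\xi_d\delta}\,\partial_\sigma\Big)e^{i\Phi}.
\]
We have $(\la\delta)^{-1}\partial_\sigma w=2\sigma/\theta$ and $(\la\delta)^{-1}\partial_\sigma(\sigma/\theta)\lc1$. So $p$ is replaced by a sum of terms $(\sigma/\theta)^js_j(w)\,\tilde p_j$, where $s_j$ is a symbol of order $-k-j$ and $\tilde p_j$ is bounded in $S^0$.

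By \eqref{layer}, the $v$-derivatives of $w$ are $O(1+\rho h/\delta)=O(1+|w|)$, up to powers of $1+|v|$. Likewise $1+|g^0|/\delta\lc(1+|w|)(1+|v|)$. Hence each term is $O((1+|g^0|/\delta)^{-k})$ together with its $v$-derivatives, up to such powers. These powers are absorbed by $a$. It remains to linearize $\Phi$ in $\xi$ by Lemma \ref{mult}.
\end{proof}

\section{$L^1$ estimates}

\begin{prop}\label{packet}
For every chart there is a conic neighborhood of $(0,e_d)$ such that all packets $\varphi$ of angle $\theta$ with center in this neighborhood satisfy
\[
\|\cD J\varphi(t)\|_{L^1(\Om)}\lc\theta,\qquad t\le T .
\]
\end{prop}

\begin{proof}
We first work in one chart, with $\theta$ small. For $0\le N\le N_0\lc1/\theta$ put
\[
\varphi_N=\big(-e^{\pm2i\vartheta(\om(D))}\big)^N\varphi,\qquad u=\sum_{N<N_0}\cG\big(A_\mp(-\om(D))^{-1}\varphi_N\big).
\]
By \eqref{airy} and \eqref{trace} the boundary values telescope:
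\[
u|_Y=J\varphi-J\varphi_{N_0}.
\]
By Lemma \ref{mult}, $\varphi_N$ is a packet, and $A_\mp^{-1}\varphi_N$ is $\la^{1/6}\theta^{1/2}$ times a packet with center $(y^N,\xi^0)$. Here $y^{N+1}-y^N$ is a fixed vector of length $\approx\theta$, parallel to $(1,0,-\theta^2/3)$. We choose the sign so that it points forward in time, and assume that all $y^N$ stay well inside the chart.

Let $\Lambda=\partial\xi/\partial v$ and $H(z)=|\det\Lambda|(1+|\Lambda^{\mathsf T}z|)^{-k}$ with $k>d$. Then $\int H\lc1$. Lemma \ref{airylemma} gives, for $x\in\Om$ and up to a negligible term,
\begin{equation}\label{pointwise}
|u(t,x)|\lc(\la\theta)^{1/2}\sum_{N<N_0}\int\frac{H(\nabla_\xi\Phi^0-y^N)}{(1+|g^0|/\delta)^{k}}\,d\sigma .
\end{equation}
The same bound holds for derivatives, with additional powers of $\la$. As $k$ is arbitrary, \eqref{layer} shows that $u$ is negligible unless $\rho$ is small and $\nabla_\xi\psi$ is close to some $y^N$. So the cutoff in the definition of $\cG$ is harmless, and $\Box u\equiv0$ in $\R\times\Om$. Therefore
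\begin{equation}\label{step}
\cD J\varphi\equiv u+\cD J\varphi_{N_0}.
\end{equation}

Now fix $t$ and integrate \eqref{pointwise} over $x\in\Om$. By (b) we may use $z=\nabla_\xi\Phi^0$ and $g^0$ as variables. By (a), $|z_1-s(z')|\lc|\sigma|+\rho$. So \eqref{layer} gives
\[
(1+|g^0|/\delta)^{-1}\lc\big(1+|z_1-s(z')|/\theta\big)^{-2}.
\]
We use this for one factor in \eqref{pointwise}, integrate the other $k-1\ge2$ factors in $g^0$, and translate $z$ by $y^N$. The result is
\[
\|u(t)\|_1\lc(\la\theta)^{1/2}\delta\int H(z)\sum_N\Big(1+\frac{|z_1+y_1^N-s(z'+(y^N)')|}\theta\Big)^{-2}dz .
\]
The expression in the numerator is monotone in $N$, with increments of size $\approx\theta$. So the sum is $O(1)$, and $\|u(t)\|_1\lc(\la\theta)^{1/2}\delta=\theta$.

Finally, follow the gliding ray through the base point of the given chart up to time $T+1$. Divide it into finitely many segments, each well inside a chart. Suppose that the center of $\varphi$ is near the beginning of a segment. Choose $N_0\lc1/\theta$ so that the center of $\varphi_{N_0}$ is near its end. If $\tilde J$ belongs to the next chart, then Lemma \ref{change} applies to $\tilde J^{-1}J$, by Proposition \ref{MT}(ii). Thus $J\varphi_{N_0}\equiv\tilde J\tilde\varphi$ with a packet $\tilde\varphi$ of angle $\approx\theta$, and \eqref{step} can be applied again.

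If the initial neighborhood is small enough, this can be repeated along all the segments. The last remainder is negligible on $Y$ for $t\le T$, so it does not contribute.
\end{proof}

\section{Decomposition of the wave operator}

Theorem \ref{mainL1} is contained in the following refined statement.

\begin{theorem}\label{refined}
Let $T_\la=\chi(P/\la)e^{itP}$ with $t_0\le t\le T$. Then
\begin{equation}\label{estA}
\|T_\la f\|_1\lc\la^{\frac{d-1}2}\|f\|_1 .
\end{equation}
If $f$ is supported in a ball of radius $r\in[\la^{-1},1]$, then
\begin{equation}\label{estB}
\|T_\la f\|_1\lc\la^{\frac{d-1}2}(\la r)^{-1/16}\,r^{d/2}\|f\|_2 .
\end{equation}
\end{theorem}

For \eqref{estB} it suffices to obtain the factor $(\la r)^{-1/8}$ when $r\le\la^{-1/2}$. The general case follows by covering the ball with balls of radius $(r/\la)^{1/2}$ and using the Cauchy--Schwarz inequality.

Let $Z_\la$ be the operator $\chi(D_t/\la)$ with its kernel smoothly truncated to $|t|<t_0/2$. Applied to the left side of \eqref{dirichlet} it gives $(2iP)^{-1}T_\la f$, up to a negligible term. By \eqref{bern} it is enough to prove the two estimates, with an additional factor $\la^{-1}$, for $Z_\la Ef(t)$ and $\cD Z_\la QKf(t)$. Here $Q$ belongs to a finite pseudodifferential partition of unity over a large compact part of $Y$. By compactness we may assume that $Q$ is supported in an arbitrarily small conic neighborhood of a given covector.

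\subsection{\it Fourier integral estimates}
The free propagator is locally a sum of canonical operators of order $-1$, and $Z_\la$ restricts the frequency to $|\xi|\approx\la$. For such operators both estimates follow from Lemma \ref{plates}, because
\begin{equation}\label{arith}
r^{1/2}=\la^{\frac{d-1}2}(\la r)^{-\frac{d-1}2}r^{d/2}.
\end{equation}

For the next cases we use the classical constructions of \cite[Ch.~IX]{Ta}. Let the covector be hyperbolic. The function $K^*Q^*g$ is the value at $t=0$ of the backward solution of $\Box v=(Q^*g)\delta_Y$. Two geodesics pass through the covector, and $v$ is obtained by joining along $Y$ two free waves carried by them. Modulo smooth functions, only the wave whose past lies on the side of $\Om$ contributes to $v$ in $\Om$, and the future part of that wave does not meet $\Om$ again. Hence $QK$ is the restriction of a canonical operator of order $-1$ to functions supported in $\Om$.

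The broken ray issued from the covector has finitely many reflections up to any given time, all transversal, because $\partial\Om$ is strictly convex. Geometrical optics therefore represents $\cD QK$ as a finite sum of canonical operators of order $-1$, restricted to $\Om$. So Lemma \ref{plates} applies again.

If the covector is elliptic or glancing and lies over a time $\bar t\ne0$, then $QK$ is smoothing, since a geodesic tangent to $\partial\Om$ has no other point in $\Om$. If it is elliptic and $\bar t=0$, the elliptic parametrix shows that $\cD QK$ is smoothing for $t\ge t_0/2$.

There remains a glancing covector over $\bar t=0$. We take a chart there with $\cU\subset\{|t|<t_0/2\}$.

\subsection{\it The boundary trace near a glancing point}
On $Y$ we have $\partial_\rho G_A=e^{i\psi_0}(q_0A(-\om)+q_1A'(-\om))$, where $q_1=\partial_\rho p_1-p_0\partial_\rho\zeta$ is elliptic of order $2/3$. Let $J_1F=\int e^{i\psi_0}q_1\widehat F\,d\xi$.

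Let $\beta_\la=\beta(\cdot/\la)$, with $\beta\in C_c^\infty$ supported in a narrow cone about $e_d$. Let $\chi_0(\om)$ vanish for $\om\le1/2$ and equal $1$ for $\om\ge1$. The next lemma is the transpose of a formula for the single layer potential; compare \cite{Ga}.

\begin{lemma}\label{source}
There are a choice of sign and a constant $c\ne0$ such that, near $y=0$, one has $\chi_0(\om(D))\beta_\la(D)J_1^*Kf\equiv F_1$, where
\[
\widehat F_1(\xi)=c\,\chi_0(\om)\beta_\la(\xi)A_\mp(-\om)\int_\Om\overline{G(0,x,\xi)}f(x)\,dx .
\]
\end{lemma}

\begin{proof}
Let $\widehat F=\chi_0(\om)\beta_\la(\xi)e^{-iy\cdot\xi}$ and define
\[
v=\int G\,A_\pm(-\om)\widehat F\,d\xi\quad(\rho\ge0),\qquad v=\int G_{A_\pm}\Ai(-\om)\widehat F\,d\xi\quad(\rho\le0).
\]
For $\rho\le0$ we have $\zeta\ge\om\ge1/2$, so $\Box v\equiv0$ on both sides of $Y$. The two traces agree. The jump of $\partial_\rho v$ is $J_1F$ times the Wronskian of $\Ai$ and $A_\pm$, which is a nonzero constant.

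We next locate $v$. Let $\delta_0$ be a small upper bound for $|y|+|(\alpha,\eta)|^{1/2}$. For $\rho\le0$ insert \eqref{airy} and integrate by parts in $\xi$; each step gains $\la^{-1/3}$. Put $\varsigma=(\alpha-\rho e)^{1/2}$, so that $|\rho|\lc\varsigma^2$. We find that $v$ is negligible unless, for some $\xi$ in the support,
\[
\nabla_\xi\psi(t,x,e_d)=\mp\varsigma e_1+O(\varsigma^2+\delta_0).
\]
This places $(t,x)$ within $O(\varsigma^2+\delta_0)$ of the point with parameter $\mp\varsigma$ on the gliding ray. For one of the signs it implies $t\le-c'\varsigma+O(\delta_0)$ with $c'>0$. For $\rho\ge0$ the same argument, with \eqref{Phi}, confines $(t,x)$ to an $O(\delta_0)$ neighborhood of the base point.

So on $\{t>-\delta_0\}$ the function $v$ is negligible outside a small neighborhood of the base point. After the cutoff, $\Box v$ is there a nonzero multiple of $(J_1F)\delta_Y$, plus terms negligible on each side of $Y$. Pairing with $Ef$ and using \S\ref{free}, we see that $\langle Kf,J_1F\rangle$ is a constant multiple of $\langle f,v(0,\cdot)\rangle$, up to a negligible error. This is the assertion at the point $y$.
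\end{proof}

Take $Q$ supported very close to the covector, and $\beta_\la=1$ near the frequencies that correspond to $Z_\la Q$. Since $J$ and $J_1$ have the same phase, $Z_\la Q\equiv\la^{-2/3}JR_\la J_1^*$. Here $R_\la$ is a pseudodifferential operator of order $0$ whose symbol is supported where $|\xi|\approx\la$ and $(y,\xi/|\xi|)$ is close to $(0,e_d)$. By Lemma \ref{source},
\begin{equation}\label{split}
Z_\la QKf\equiv\la^{-2/3}JR_\la(F_0+F_1),
\end{equation}
where $\widehat F_0$ is supported in $\{\om\le1\}$ and $\|F_0\|_2\lc\la^C\|f\|_1$.

The term $F_0$ does not propagate. Indeed $R_\la$ shifts frequencies by at most $\la^{1/4}$, up to negligible terms. So we may restrict the Fourier transform of $R_\la F_0$ smoothly to $\{\om\le2\}$, and form
\[
u=\cG\big(\Ai(-\om(D))^{-1}R_\la F_0\big).
\]
Then $u|_Y\equiv JR_\la F_0$. By \eqref{quot} the integrand has the factor $\exp(-c\rho\la^{2/3})$. Hence $\Box u\equiv0$, because $r_0$ and $r_1$ vanish to infinite order on $Y$. Also by \eqref{quot}, each integration by parts in $\xi$ gains $\la^{-1/3}$, so $u$ is negligible away from the base point. Thus $\cD JR_\la F_0\equiv u$, which vanishes for $t\ge t_0$.

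\subsection{\it Proof of Theorem \ref{refined}, conclusion}
Split $F_1=\sum_\theta F^\theta$ smoothly into parts with $\alpha\approx\theta^2$, where $\theta\gtrsim\la^{-1/3}$ is dyadic. Split $F^\theta$ further by a partition of unity into boxes with sides $h,h,\eps$ in the variables $\sqrt\alpha,\eta,\xi_d/\la$. The cutoffs are amplitudes.

Suppose that the integral $\int_\Om\overline Gf\,dx$, multiplied by these cutoffs, is the Fourier transform of a superposition of packets of mass $m_\theta$. The factor $A_\mp(-\om)$ multiplies the mass by $\la^{-1/6}\theta^{-1/2}$, by Lemma \ref{mult}. The operator $R_\la$ preserves packets by Lemma \ref{change}, and makes those with center away from $(0,e_d)$ negligible. So Proposition \ref{packet} gives
\begin{equation}\label{mass}
\la^{-2/3}\|\cD JR_\la F^\theta(t)\|_1\lc\la^{-5/6}\theta^{1/2}m_\theta .
\end{equation}
We estimate $m_\theta$ in two ways.

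First fix $x\in\Om$ and apply Lemma \ref{airylemma} with $k=3$ to each box. There are $O(h^{2-d}/\eps)$ choices of $\eta^0$ and $b$. For each of them the values of $g^0$ for the different boxes are separated by $\gtrsim\theta h$. Therefore
\[
\sum(1+|g^0|/\delta)^{-2}\lc\delta/(\theta h)=\theta^{-1/2}.
\]
By \eqref{layer} the remaining factor is $\lc(1+\sigma^2/\theta^2)^{-1}$, whose integral is $O(\theta)$. Hence
\[
m_\theta\lc\la^{1/3}\theta^{1/2}h^{2-d}\eps^{-1}\|f\|_1 .
\]
By \eqref{scales}, the right side of \eqref{mass} is then
\begin{equation}\label{gain}
\lc\frac\theta\eps\,\la^{\frac{d-3}2}\|f\|_1\lc\theta^{1/2}\la^{\frac{d-3}2}\|f\|_1 .
\end{equation}
Summation in $\theta$ proves \eqref{estA}.

Now let $f$ be supported in a ball of radius $r\in[\la^{-1},\la^{-1/2}]$. The adjoint of $F\mapsto\cG F(0,\cdot)$ is canonical of order $-1/6$. By Lemma \ref{plates} it maps $f$, at frequency $\la$, to a superposition of plates of mass $\la^{-1/6}r^{1/2}\|f\|_2$. Our boxes cut a plate into packets of total mass $O((\theta\eps)^{-1})=O(\theta^{-2})$. By \eqref{arith}, the right side of \eqref{mass} is therefore also
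\[
\lc\theta^{-3/2}(\la r)^{-1/2}\la^{\frac{d-3}2}r^{d/2}\|f\|_2 .
\]
We use this for $\theta\ge(\la r)^{-1/4}$, and \eqref{gain} with $\|f\|_1\lc r^{d/2}\|f\|_2$ for smaller $\theta$. The sum has the factor $(\la r)^{-1/8}$, which proves \eqref{estB}.\qed

\section{Hardy space estimates and proof of Theorem \ref{main}}

By duality we may assume $1<p\le2$. Choose $\chi$ equal to $1$ on $[1/2,2]$. Let $c$ be a cutoff in a coordinate patch of $\widetilde\Om$, and for $f$ on $\R^d$ put $U_jf=T_{2^j}(1_\Om cf)$. We claim that
\begin{equation}\label{hardy}
\sum_{j\ge0}2^{-j\frac{d-1}2}\|U_jf\|_1\lc\|f\|_{H^1(\R^d)} .
\end{equation}
Let $f$ be an atom supported in a ball of radius $r$, so that $\|f\|_2\le r^{-d/2}$ and $\int f=0$. The terms with $2^jr\ge1$ are summed by \eqref{estB}, applied with radius $\min\{r,1\}$.

For the other terms take $\tilde\chi\in C_c^\infty(0,\infty)$ with $\tilde\chi\chi=\chi$, and let $v=\tilde\chi(2^{-j}P)F$ with $|F|\le1$. Then $v$ vanishes on $\partial\Om$, and $|v|+4^{-j}|\Delta v|\lc1$ by \eqref{bern}. Elliptic regularity at scale $2^{-j}$ gives $|\nabla v|\lc2^j$. So the extension of $v$ by zero has Lipschitz constant $O(2^j)$, and by duality
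\[
\|\tilde\chi(2^{-j}P)(1_\Om cf)\|_1\lc2^jr .
\]
Together with \eqref{estA} this proves \eqref{hardy}.

We also have $\sum\|U_jf\|_2^2\lc\|f\|_2^2$. Apply complex interpolation between $H^1$ and $L^2$ (see \cite{FS}) to the family $f\mapsto(2^{-jz(d-1)/2}U_jf)_j$. After a partition of unity we get
\[
\Big(\sum_j2^{-j\gamma p}\|T_{2^j}f\|_p^p\Big)^{1/p}\lc\|f\|_p .
\]
Up to an operator of finite rank, $a(P)e^{itP}=\sum_ja_j(2^{-j}P)\,2^{-j\gamma}T_{2^j}$, with $a_j$ bounded in $C_c^\infty(1/2,2)$. Finally,
\[
\Big\|\sum_ja_j(2^{-j}P)F_j\Big\|_p\lc\Big(\sum_j\|F_j\|_p^p\Big)^{1/p}.
\]
This holds for $p=1$ by \eqref{bern}, for $p=2$ by orthogonality, and in between by interpolation. Theorem \ref{main} follows.\qed

\section{Proof of Theorem \ref{counter}}

Let $\gamma(p)$ be the infimum of the $\gamma$ for which $P^{-\gamma}e^{iP}$ is bounded on $L^p(\Om)$, where $\Om\subset\R^2$. By \eqref{bern} it is the growth exponent of $\|\chi(P/\la)e^{iP}\|_{L^p\to L^p}$. So it is convex in $1/p$, invariant under duality, and at most $2|1/p-1/2|$. A convex function that lies below an affine function on an interval and touches it at an interior point coincides with it. Hence it suffices to find a domain with $\gamma(3)\ge1/3$.

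The notation of this section is independent of the preceding ones. Fix an integer $K\ge1$ and an even integer $j$, let $M$ be large, and put
\[
R=M^K,\qquad\theta=M^{-K-2},\qquad\la=M^{j+2K+9}.
\]
For $\tau\in[\la,2\la]$ let $\hbar=(\tau R\theta^3)^{-1}\approx M^{-j-3}$. Implicit constants may depend on $j$ and $K$, but \emph{exponents denoted by $C$ depend only on $K$}. We construct about $M^j$ waves which pass through one point at time $0$ and hardly overlap at a later time.

\subsection{\it A chain of circular arcs}
Write $e(\phi)=(\cos\phi,\sin\phi)$. Given $\Lambda\in[M,M+1]^j$, put $\psi_0=0$ and $\psi_i=\psi_{i-1}+\theta\Lambda_i$. Fix an even $b\ge0$ in $C_c^\infty(-\frac12,\frac12)$ with $\int b=10$. Consider the convex curve whose radius of curvature, at the point with tangent $e(\psi)$, is
\[
R\Big(1+\sum_{0<i<j}b\big((\psi-\psi_i)/\theta\big)\Big),\qquad-10\theta\le\psi\le\psi_j .
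\]
At both ends let the curvature decrease smoothly to zero over a length $R\theta/2$. The curve has length $O(1/M)$, and the $k$th derivative of its curvature is $O(M^{2k-K})$. It contains arcs of $j$ circles of radius $R$. Their centers satisfy $c_{i+1}-c_i=\ell e(\psi_i)$ with $\ell=10R\theta(1+O(\theta^2))$.

To the line through $x$ with direction $e(\phi)$ we assign coordinates $p$ and $\mu$, relative to the $i$th circle, by
\[
(x-c_i)\wedge e(\phi)=R\cos\theta p=R+R\theta^2\mu .
\]
Thus $\mu=-p^2/2+O(\theta^2)$. The line meets the circle at the points with tangents $e(\phi\mp\theta p)$, and a reflection adds $2\theta p$ to $\phi$. If $\phi=\psi_i+\theta q$, the coordinate relative to the next circle is $\mu+V'(q)$, where
\[
V(q)=\frac{\ell\cos\theta q}{R\theta^3},\qquad V'(q)=-10q+O(\theta^2).
\]

Let $x_0=c_1-(0,R\cos\theta)$. For each integer vector $N\in[0.3M,0.4M]^j$ we seek a billiard ray from $x_0$ with $N_i$ reflections on the $i$th arc and final direction $\psi_j+\theta$. Let $\psi_i+\theta q_i$ be its direction after the $i$th arc, and $\theta q_0$ its initial direction. The conditions are
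\begin{gather*}
2N_ip_i=\Lambda_i+q_i-q_{i-1},\qquad q_0=(p_1^2-1)^{1/2}+O(\theta^2),\qquad q_j=1,\\
q_i=\tfrac1{20}(p_{i+1}^2-p_i^2)+O(\theta^2)\qquad(0<i<j).
\end{gather*}
By the contraction principle they have a solution $p\in[1.2,1.8]^j$, with bounded derivatives in $\Lambda$, and
\begin{equation}\label{pi}
p_i=M/(2N_i)+O(1/M).
\end{equation}
Since $|q_i|\le0.1$ for $0<i<j$, all reflections take place on the circular arcs, at distance $\gtrsim R\theta$ from their ends. The last ray makes an angle at least $\theta/2$ with the final tangent of the curve.

\subsection{\it Waves along the rays}
To each segment of such a ray we attach a solution of $(\Delta+\tau^2)W=0$ of the form
\[
W(x)=\la^{1/2}\int e^{i\tau((x-c_i)\cdot e(\phi)+R\phi)}A(q)\,dq,
\]
where $q=(\phi-\psi_{i-1})/\theta$ or $q=(\phi-\psi_i)/\theta$. Passing to the center $c_{i+1}$ multiplies $A$ by $e^{iV/\hbar}$.

At the point of the $i$th circle with tangent $e(\psi)$ we have $(x-c_i)\cdot e(\phi)=R\sin(\psi-\phi)$. So the trace of $W$ on the circle is a convolution. Near the two ends of the chord it is given by Fourier multipliers $h_+(\mu)$ and $h_-=\overline{h_+}$, where $\mu/\hbar$ is the frequency in $q$ and
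\[
h_+(\mu)=\int\exp\Big(\frac i\hbar\Big(\frac{\sin\theta\sigma-\theta\sigma}{\theta^3}-\mu\sigma\Big)\Big)\chi_+(\sigma)\,d\sigma .
\]
Here $\chi_+\in C_c^\infty(0,\infty)$ equals $1$ on $[1/2,3]$. The traces of two consecutive waves cancel if the second is obtained from the first by the multiplier $-h_+/h_-$. Stationary phase at $\sigma=p$ gives
\begin{equation}\label{reflect}
-h_+/h_-=i\,e^{iH(\mu)/\hbar}(1+O(\hbar)),\qquad H'(\mu)=-2p .
\end{equation}
The error bound persists under $\partial_\mu$ and $\tau\partial_\tau$.

We call $A=e^{iS(q)/\hbar}a(q,\tau)$ a \emph{state of width $w$} on the line $(q^0,\mu^0)$ if:
\begin{itemize}
\item $S$ is independent of $\tau$, $S'$ is bounded in $C^\infty$, and $S'(q^0)=\mu^0$;
\item $a$ is supported in $|q-q^0|\lc w$, and $(w\partial_q)^k(\tau\partial_\tau)^la=O(w^{-1/2})$ for all $k,l$;
\item $w^{1/2}a(q^0,\tau)$ differs by $o(1)$ from a constant of size $\approx1$.
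\end{itemize}
Let $w_0=M^{-j/2-1}$. Suppose that $w_0\le w\lc M^{-2}$ and $-S''\approx1$. Then $n\lc M$ reflections produce, up to a negligible term, a state of width $(1+n)w$ on the reflected line. Its phase is the critical value in $(\tilde q,\mu)$ of
\begin{equation}\label{crit}
S(\tilde q)+\mu(q-\tilde q)+nH(\mu).
\end{equation}
To see this, compute the Fourier transform of $A$ by stationary phase. The expansion proceeds in powers of $\hbar/w^2\lc1/M$. Multiply by the $n$th power of \eqref{reflect}, noting that $n\hbar\ll1$, and invert the Fourier transform. The new critical point is given by $q=\tilde q(\mu)+2np(\mu)$, where $\tilde q$ is the inverse function of $S'$. Both $\tilde q$ and $p$ decrease in $\mu$ at a rate $\approx1$. So stationary phase applies again, with large parameter $(1+n)/\hbar$. This proves the claim, and shows that the new phase has second derivative $O(1/(1+n))$. The same argument applies to inverse reflections when $S''\approx1$.

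On the segment between the arcs $j/2$ and $j/2+1$ we take a state of width $w_0$ with
\[
S=\mu^0(q-q^0)+\tfrac52(q-q^0)^2
\]
relative to the first of the two circles. Then $S''=5$ and $(S+V)''=-5+o(1)$, so this state can be propagated in both directions. After each arc $S''=O(1/M)$, and adding $V$ (or subtracting it, in the backward direction) restores the hypothesis. On the first and on the last segment we arrive at states of width $\approx1/M$ with $S''=O(1/M)$.

Let $W_0,W_1,\dots$ be the waves so obtained. By integration by parts, $W_n$ is negligible at points whose distance from its line is $\gtrsim\theta(R\theta+r)$, where $r$ is the distance from the beginning of the segment. Choose a cutoff $\chi_n$ adapted to a thin neighborhood of this shape. It extends a small multiple of $R\theta$ beyond the points where the line crosses the curve, and for the last ray it extends to $r=2$. Normalize the phases so that the critical value of the phase of $W_0$ at $x_0$ is $0$. Then the phase on the ray is $\tau$ times the arclength from $x_0$. With a nonzero $\chi\ge0$ in $C_c^\infty(1,2)$ put
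\[
u_N(t,x)=\la^{-1}\int\chi(\tau/\la)e^{-i\tau t}\sum_n\chi_n(x)W_n(x)\,d\tau .
\]
Integration by parts in $\tau$ shows that, for $0\le t\le5/4$, the backward end of the first chord and the far end of the last ray contribute negligibly. For these times $\Box u_N\equiv0$ on the inner side of the curve, and the trace of $u_N$ on the curve is negligible. We subtract a negligible function to make the trace zero.

At $x_0$ the phase of $W_0$ has second $q$-derivative $(q_0+o(1))/\hbar\approx1/\hbar$. After multiplying $u_N$ by a unimodular constant, stationary phase gives
\[
\operatorname{Re}u_N(0,x_0)\gtrsim1,\qquad|\nabla u_N(0,x)|\lc\la M^C\quad\text{for }|x-x_0|\le1/\la .
\]
There are $\approx M^j=\la M^{-2K-9}$ vectors $N$. So $u=\sum_Nu_N$ satisfies
\begin{equation}\label{focus}
\|u(0)\|_3\gtrsim M^{-C}\la^{1/3}.
\end{equation}

\subsection{\it Separation of the wave fronts}
Use coordinates attached to the last arc, and let $x_*$ be its endpoint. For $3/4\le t\le5/4$ only the last wave matters. It is negligible outside
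\[
D=\{x_*+re(\psi_j+\theta q):\ \tfrac12\le r\le\tfrac32,\ |q-1|\le B/M\},
\]
where $B$ is a constant. On $D$ its phase has second $q$-derivative of size $\tau\theta^2$; let $\tau\ell_N(x)$ be the critical value. Stationary phase, followed by integration by parts in $\tau$, gives
\begin{equation}\label{sheet}
|u_N(t,x)|\lc M^C\,1_D(x)\,1_{\{|\ell_N(x)-t|\le\kappa\}},\qquad\kappa=M/\la,
\end{equation}
up to a negligible term.

We differentiate $\ell_N(x)$ in $\Lambda$. It is the difference of two critical values built from \eqref{crit}, one leading from the middle state to $x$ and one leading back to $x_0$. The parameter $\Lambda_i$ enters through the change of origin from $\psi_{i-1}$ to $\psi_i$, which contributes $R\theta+R\theta^3\mu$ to the derivative. Here $\mu$ is within $O(1/M)$ of its value on the central ray. It also enters through $(q^0,\mu^0)$ in the middle phase, and the two contributions of this kind cancel up to $O(R\theta^3w_0)$. By \eqref{pi},
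\begin{equation}\label{grad}
\frac{\nabla_\Lambda(\ell_N-\ell_{N'})(x)}{R\theta^3}=\nu_N-\nu_{N'}+O(1/M),\qquad\nu_N=\Big(-\frac{M^2}{8N_i^2}\Big)_{i=1}^j .
\end{equation}
The points $\nu_N$ lie in a bounded set and are separated by $\gtrsim1/M$.

Fix $x\in D$ and a triple $N,N',N''$, ordered so that $|\nu_N-\nu_{N'}|$ is the largest of the three distances. We estimate the measure of the set of $\Lambda$ for which the three numbers $\ell(x)$ lie within $2\kappa$ of each other. Let $B'$ be a large constant.

(i) There are $O(M^j)$ triples with $|\nu_N-\nu_{N'}|\le B'/M$. For them we use the bound $1$.

(ii) There are $O(M^{2j+1})$ other triples for which $\nu_{N''}$ is within $B'/M$ of the line through $\nu_N$ and $\nu_{N'}$. By \eqref{grad}, applied in the direction of that line, the measure is $O(M^C\kappa)$.

(iii) For the remaining triples choose $|c|\le1$ so that $\nu_{N''}-\nu_N-c(\nu_{N'}-\nu_N)$ is orthogonal to $\nu_{N'}-\nu_N$. Consider $\ell_{N'}-\ell_N$ and $\ell_{N''}-\ell_N-c(\ell_{N'}-\ell_N)$, each divided by $R\theta^3$ times the length of the corresponding vector. By \eqref{grad} their gradients are within $1/4$ of two fixed orthonormal vectors. They define a bi-Lipschitz map on each plane section of the cube parallel to these vectors, so the measure is $O(M^C\kappa^2)$.

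Let $n(t,x)$ be the number of $N$ with $|\ell_N(x)-t|\le\kappa$. Since $\kappa\le M^{-j}$,
\[
\int_{[M,M+1]^j}\int_{3/4}^{5/4}\int_Dn(t,x)^3\,dx\,dt\,d\Lambda\lc\kappa\big(M^j+M^{2j+C}\kappa+M^{3j+C}\kappa^2\big)\lc M^C .
\]
Let $u^{(m)}$ be defined like $u$, with an additional factor $(\tau/\la)^m$. It satisfies \eqref{sheet} as well. So there are $\Lambda$ and $t\in[3/4,5/4]$ with
\begin{equation}\label{spread}
\|u^{(m)}(t)\|_3\lc M^C,\qquad m=-1,0,1,2 .
\end{equation}
We dilate the whole configuration by $1/t$, so that this time becomes $1$.

\subsection{\it The domain}
For $k=1,2,\dots$ carry out the construction with $K=2k+1$, with $j$ so large that $M^{C+1}\le\la^{1/k}$, and with $M=M_k$ large. Let $\theta_k$, $\la_k$, $u_k$ be the resulting objects. Join the curves end to end in the order of $k$, continue from their limit point with a straight segment of length $3$, and close up to a smooth convex curve. We may arrange that its interior $\Om$ contains a strip of height $1$ above this part of the boundary.

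If $M_k$ increases fast enough, the curvature of the $k$th curve is at most $1/k$ in $C^k$, so $\partial\Om$ is $C^\infty$. Moreover, the later curves turn by less than $\theta_k/10$ in total. So the last ray of the $k$th construction passes above them and above the segment, together with its cutoff. Thus $u_k$ vanishes on $\partial\Om$ for $0\le t\le1$. The negligible errors do not depend on the rest of the boundary, and we may assume that they are $O(\la_k^{-10})$.

Suppose that $P^{-\gamma}e^{iP}$ is bounded on $L^3(\Om)$, with $0\le\gamma<1/3$. Then so is its complex conjugate. By Duhamel's formula and the embedding $H_0^1\subset L^3$,
\[
u_k(0)=\cos(P)\,u_k(1)-P^{-1}\sin(P)\,\partial_tu_k(1)+O_{L^3}(1).
\]
Up to bounded factors and negligible terms, $Lu_k^{(m)}$ equals $\la_k^2u_k^{(m+2)}$ and $\partial_tu_k$ equals $\la_k^{-1}Lu_k^{(-1)}$. We use \eqref{spread} and the moment inequality $\|L^sv\|_3\lc\|v\|_3^{1-s}\|Lv\|_3^s$, $0\le s\le1$. They give
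\[
\|u_k(0)\|_3\lc\|L^{\frac\gamma2}u_k(1)\|_3+\la_k^{-1}\|L^{\frac{\gamma+1}2}u_k^{(-1)}(1)\|_3+1\lc\la_k^{\gamma+1/k},
\]
with constants independent of $k$. By \eqref{focus} the left side is at least $\la_k^{1/3-1/k}$. This is a contradiction for large $k$, so $\gamma(3)\ge1/3$.\qed

\end{document}
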